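\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Char}{\mathrm{Char}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\kk}{\mathbf k}
\newcommand{\Max}{\mathcal M}

\begin{document}

\title{On the linear independence of algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the links of irreducible plane curve singularities are
linearly independent in the smooth knot concordance group, answering a
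question asked by Rudolph in 1976. The proof uses plumbing descriptions of
cyclic branched covers, whose correction terms and upsilon invariants
are given by maximizing the squares of characteristic vectors.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{OSplumb}, Ozsv\'ath and Szab\'o showed that the Heegaard Floer
homology of certain negative-definite plumbed three-manifolds is governed
by the characteristic vectors of the plumbing. In particular, if the tree
$G$ has at most two bad vertices, then the correction terms of its
boundary are
$$d(Y(G),\spinc)=\max_{\kk\in\Char_\spinc(G)}\frac{\kk^2+|G|}{4}.$$
This description has since been extended to all negative-definite trees
(see~\cite{Nemethi}, \cite{Zemke}, \cite{Khan}), and to knots in the
corresponding three-manifolds (see~\cite{OSSknots}, \cite{Alfieri},
\cite{BLZ}). The purpose of this paper is to apply it to a problem in knot
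concordance.

An \emph{algebraic knot} is the link of an irreducible singular germ of a
complex plane curve. Rudolph~\cite{Rudolph} asked whether these knots
are linearly independent in the concordance group, and the affirmative
statement is known as Rudolph's conjecture. Litherland~\cite{LithSig}
proved it for torus knots, using signatures. Livingston and
Melvin~\cite{LM} then found linear combinations of algebraic knots which are
algebraically slice, so Seifert forms cannot decide the question.
Miyazaki~\cite{Miyazaki} showed that no non-trivial linear combination is
ribbon (see also~\cite{Baker}). Thus the slice-ribbon conjecture would
imply Rudolph's.

The unconditional results beyond signatures have come from Casson--Gordon
theory. Hedden, Kirk and Livingston~\cite{HKL} proved independence for an
infinite family of $(2,q)$ torus knots together with the $(2,q)$ cables of
the trefoil. The most general earlier result of which we are aware is due
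to Conway, Kim and Politarczyk~\cite{CKP}. It treats iterated torus knots with cabling
parameters $(p,q_1),\ldots,(p,q_n)$, where $p$ is one fixed prime power and
$q_n$ is a prime which is coprime to the other $q_i$. We prove the
conjecture with no restriction on the parameters.

To fix notation, we recall the description of algebraic knots as
iterated cables (see~\cite{EN}). Let $J_{p,q}$ denote the $(p,q)$ cable of
$J$, where $p$ is the winding number.

\begin{defn}
\label{def:Algebraic}
Let $N(J)=1$ when $J$ is the unknot. The algebraic knots are, recursively,
the cables $K=J_{p,q}$ where $J$ is the unknot or an algebraic knot, $p$ and
$q$ are coprime, and
$$p\geq 2,\qquad q>p\,N(J).$$
For such a knot, let $N(K)=pq$. We call $(p,q)$ the \emph{outer parameters}
of $K$.
\end{defn}

\begin{theorem}
\label{thm:Main}
The algebraic knots are linearly independent in the smooth concordance
group. That is, if $K_1\#\cdots\#K_a$ and $K'_1\#\cdots\#K'_b$ are smoothly
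concordant connected sums of algebraic knots, then $a=b$ and, after
reordering, $K_i=K_i'$ for all $i$.
\end{theorem}

\begin{cor}
A connected sum of algebraic knots and mirrors of algebraic knots is
smoothly slice if and only if it is ribbon.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:Main}, a slice knot of this kind has the form $K\#-K$.
\end{proof}

\begin{remark}
The results of~\cite{LithSig}, \cite{HKL} and~\cite{CKP} hold in the
topological concordance group. Our argument is smooth, as is Rudolph's
question, and it says nothing about locally flat concordance.
\end{remark}

The idea is the following. Given a relation, choose a summand $K=J_{p,q}$
with $q$ as large as possible, and a prime $r$ dividing $p$. The $r$-fold
branched cover of $K$ bounds a negative-definite plumbing. Its
characteristic vectors give a closed formula for the upsilon invariant of
the lifted knot in every $\SpinC$ structure. Viewed as a function of the
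$\SpinC$ structure, this invariant does not split as a sum, and it
determines $K$. On the other hand, a sum of such functions, one for each
knot in the relation, vanishes on a metabolizer. A Fourier transform
shows that the metabolizer must then match $K$ with a single other summand,
and this summand has to be $-K$.

Floer invariants of lifted knots were introduced as concordance
obstructions by Grigsby, Ruberman and Strle~\cite{GRS}. The version used
here is due to Alfieri, Celoria and Stipsicz~\cite{ACS}. It matters that
these obstructions, unlike those of Casson and Gordon~\cite{CG}, apply to
elements of the metabolizer of arbitrary order. This feature of correction
terms was exploited by Kim and Livingston~\cite{KL}.

In Section~\ref{sec:Proof} we deduce Theorem~\ref{thm:Main} from three
properties of the invariants of a single knot
(Theorem~\ref{thm:Properties}). We calculate the invariants in
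Section~\ref{sec:Calc}, and we establish the three properties in
Section~\ref{sec:Properties}.

\section{Proof of Theorem~\ref{thm:Main}}
\label{sec:Proof}

All Floer homology groups are taken with coefficients in $\Z/2\Z$. Let $L$
be a null-homologous knot in a rational homology three-sphere $Y$, and let
$\spinc\in\SpinC(Y)$. The knot Floer complex of $(Y,L,\spinc)$ has two Maslov
gradings $\mathrm{gr}_w$ and $\mathrm{gr}_z$. For $t\in[0,2]$, the invariant
$\Upsilon_{L,\spinc}(t)$ is the largest value of
$(1-\frac t2)\mathrm{gr}_w+\frac t2\mathrm{gr}_z$ on a homogeneous
non-torsion element of the $t$-modified knot Floer homology
(see~\cite{OSSupsilon}, \cite{ACS}). It is a continuous function of $t$, with
$\Upsilon_{L,\spinc}(0)=d(Y,\spinc)$. We use two properties
(see~\cite{ACS}, and also~\cite{ZemkeGr}):
\begin{itemize}
\item $\Upsilon$ is additive under connected sums of triples $(Y,L,\spinc)$;
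\item $\Upsilon$ agrees at the two ends of a smooth $\SpinC$ rational
homology cobordism which contains a smooth annulus joining the two knots.
\end{itemize}

Fix a prime $r$. For a knot $K\subset S^3$, let $\Sigma(K)$ be the $r$-fold
cyclic branched cover, and let $\widetilde K\subset\Sigma(K)$ be the lift of
$K$. The group $H(K)=H^2(\Sigma(K);\Z)$ is finite, of order prime to $r$.
By the transfer, it has no non-zero element fixed by the deck group. It follows that
$\Sigma(K)$ has a unique deck-invariant $\SpinC$ structure $\spinc_0$. For
$x\in H(K)$, define a function on $[0,2]$ by
$$U_K(x)=\Upsilon_{\widetilde K,\spinc_0+x}-\Upsilon_{\widetilde K,\spinc_0}.$$

\begin{theorem}
\label{thm:Properties}
Let $K=J_{p,q}$ be an algebraic knot, and suppose that $r$ divides $p$.
\begin{enumerate}
\item For every non-zero $x\in H(K)$, we have $\int_0^2U_K(x)(t)\,dt<0$.
\item Suppose that $H(K)=H'\oplus H''$ is a splitting into deck-invariant
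subgroups, and that
$$U_K(x'+x'')(0)=U_K(x')(0)+U_K(x'')(0)$$
for all $x'\in H'$ and $x''\in H''$. Then $H'=0$ or $H''=0$.
\item Let $\widehat K$ be an algebraic knot with outer parameters
$(\hat p,q)$, where $r$ divides $\hat p$. If there is a bijection
$\iota\colon H(K)\to H(\widehat K)$ with $U_{\widehat K}\circ\iota=U_K$, then
$\widehat K=K$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:Properties}. About the remaining
knots in a relation, we need to know only the following.

\begin{lemma}
\label{lemma:Exponent}
Let $K=J_{p,q}$ be an algebraic knot. If $r$ divides $p$, then
$H(K)\cong(\Z/q\Z)^{r-1}$. Otherwise, the exponent of $H(K)$ is less than $q$.
\end{lemma}

\begin{proof}
By the satellite formula for branched covers (see~\cite{LithSat}), $H(K)$
is isomorphic to $H(T_{p,q})$ if $r\mid p$, and to $H(T_{p,q})\oplus H(J)$ if not.
The group $H(T_{p,q})$ is $(\Z/q\Z)^{r-1}$ if $r\mid p$, it is $(\Z/p\Z)^{r-1}$
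if $r\mid q$, and it vanishes otherwise. By induction, the exponent of $H(J)$
is at most $N(J)$. So when $r\nmid p$, the exponent of $H(K)$ is at most
$pN(J)<q$.
\end{proof}

\begin{lemma}
\label{lemma:Metabolizer}
Suppose that $\sum_j\sigma_j[K_j]=0$ in the smooth concordance group, where
$\sigma_j=\pm1$. Give $\bigoplus_jH(K_j)$ the sum of the linking forms, with
signs $\sigma_j$. Then there is a deck-invariant subgroup $M=M^\perp$ such that
\begin{equation}
\label{eq:Vanishing}
\sum_j\sigma_j\,U_{K_j}(x_j)=0\qquad\text{for all $(x_j)\in M$.}
\end{equation}
\end{lemma}

\begin{proof}
Choose a concordance from the sum of the $K_j$ with $\sigma_j=-1$ to the sum
of those with $\sigma_j=1$, and let $W$ be the $r$-fold cover of
$S^3\times[0,1]$ branched along it. By~\cite{CG}, $W$ is a homology cobordism
with $\Z/r\Z$ coefficients, and the image $M$ of
$H^2(W;\Z)\to H^2(\partial W;\Z)$ is its own annihilator. Clearly $M$ is
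deck-invariant. The number of $\SpinC$ structures on $W$ is prime to $r$, so
one of them is deck-invariant, and it restricts to $\spinc_0$ on each
summand. Hence $\sum_j\sigma_j\Upsilon_{\widetilde K_j,\spinc_0+x_j}=0$ for
all $(x_j)\in M$. Now subtract the equation for $0\in M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose that there is a non-trivial relation. We write it as
$\sum_{j\geq0}\sigma_j[K_j]=0$, where knots may be repeated, but no knot
occurs with both signs. Let $(p_j,q_j)$ be the outer parameters of $K_j$, and
order the knots so that $q_0$ is maximal. Let $r$ be a prime dividing $p_0$.
Write $H_j=H(K_j)$ and $f_j=\sigma_jU_{K_j}$, and let $M$ be as in
Lemma~\ref{lemma:Metabolizer}. Equation~\eqref{eq:Vanishing} and
Theorem~\ref{thm:Properties}(1) show that $M\cap H_0=0$.

For $j\neq0$, consider the deck-invariant subgroup
$$A_j=\{a\in H_0\mid a+b\in M\text{ for some }b\in H_j\}.$$
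We claim that the $A_j$ generate $H_0$. Using the linking form
$\mathrm{lk}$, expand each $f_j$ as
$$f_j(x)=\sum_{b\in H_j}\hat f_j(b)\,e^{2\pi i\,\mathrm{lk}(b,x)},$$
where the coefficients are complex-valued functions on $[0,2]$. This turns
Equation~\eqref{eq:Vanishing} into a linear relation among characters of $M$.
Two elements define the same character of $M$ precisely when their difference
lies in $M^\perp=M$. Let $a\in H_0$ satisfy $\hat f_0(a)\neq0$. Distinct
characters are linearly independent, so some other term has the same
character as $a$. As $M\cap H_0=0$, that term comes from some $H_j$ with
$j\neq0$, and then $a\in A_j$. Consequently, if $x\in H_0$ is orthogonal to
all the $A_j$, then $f_0(x)=f_0(0)=0$, and so $x=0$. This proves the claim.

Given elements $a_j\in A_j$, choose $b_j\in H_j$ with $a_j+b_j\in M$.
Applying Equation~\eqref{eq:Vanishing} to each of these elements of $M$, and to
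their sum, we get
$$f_0\Big(\sum_j a_j\Big)=-\sum_jf_j(b_j)=\sum_jf_0(a_j).$$
If $\sum a_j=0$, then integrating over $[0,2]$ and using
Theorem~\ref{thm:Properties}(1) shows that every $a_j$ vanishes. Thus
$H_0=\bigoplus_jA_j$, and $f_0$ is additive for this splitting. By
Theorem~\ref{thm:Properties}(2), there is a single index $k$ with $A_k=H_0$.

Sending $a$ to the class of $b$, where $a+b\in M$, now gives a homomorphism
$$\iota\colon H_0\longrightarrow H_k/(M\cap H_k).$$
It is injective because $M\cap H_0=0$. So the exponent of $H_k$ is at least
$q_0$. By Lemma~\ref{lemma:Exponent} and the maximality of $q_0$, we have
$q_k=q_0$ and $r\mid p_k$. Theorem~\ref{thm:Properties}(1) therefore applies to
$K_k$, and shows that $M\cap H_k=0$. Since $|H_k|=|H_0|$, the map $\iota$ is
an isomorphism from $H_0$ to $H_k$, and
$$\sigma_0\,U_{K_0}=-\sigma_k\,U_{K_k}\circ\iota.$$
Comparing the signs of the integrals gives $\sigma_k=-\sigma_0$.
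Theorem~\ref{thm:Properties}(3) then gives $K_k=K_0$. So this knot occurs with
both signs, which is a contradiction.
\end{proof}

\section{Calculations}
\label{sec:Calc}

\subsection{A formula for $U_K$}

From now on, $K=J_{p,q}$ is an algebraic knot and $r$ is a prime dividing $p$.
We write
$$p'=p/r,\qquad P=p'q,\qquad N=N(J).$$
We use the following standard facts about plane curve singularities
(see~\cite{EN}, \cite{Wall}). Let $S$, $m$ and $g$ be the semigroup, the
multiplicity and the genus of $J$. Then $\Z_{\geq0}\setminus S$ has $g$
elements, and $2g-1$ is the largest integer not in $S$. The semigroup of $K$
is $pS+q\Z_{\geq0}$. If $m=m_1\geq m_2\geq\cdots$ are the multiplicities in the
minimal embedded resolution of $J$, then the last of them is $1$, and
\begin{equation}
\label{eq:Mult}
N=\sum_i m_i^2,\qquad 2g=\sum_i m_i(m_i-1).
\end{equation}
In particular $N>2g$. The $m_i$ which are greater than one determine $J$.
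For the unknot, we take $S=\Z_{\geq0}$ and the single multiplicity $m_1=1$.

For $y\in\Z$, let $a(y)$ be the smallest element of $S$ with
$p\,a(y)\equiv y\pmod q$. Its mean over a period is
$\bar a=\frac{q-1}2+g$. Let $b(y)\in\{0,\ldots,p'-1\}$ satisfy
$q\,b(y)\equiv y\pmod{p'}$. Define a $q$-periodic function $\delta$ and a
$p'$-periodic function $\epsilon$ on $\Z$, both vanishing at $0$, by
\begin{equation}
\label{eq:Delta}
\delta(y+1)-\delta(y)=\frac{a(y)-\bar a}{q},\qquad
\epsilon(y+1)-\epsilon(y)=\frac{b(y)}{p'}-\frac{p'-1}{2p'}.
\end{equation}
Let
$$H=\Big\{n\in(\Z/q\Z)^r\ \Big|\ \sum_i n_i=0\Big\}.$$
For $n\in H$ and $\eta\in\R$, let
$$E_{n,\eta}(y)=\sum_{i=1}^r\delta(y+n_i)+\epsilon(y)-\frac{(y-\eta)^2}{2P},
\qquad D_n(\eta)=\max_{y\in\Z}E_{n,\eta}(y).$$
The function $D_n$ is continuous, and has period $P$. Finally, let
\begin{align*}
c&=pg+\frac{q+1-p}2,\\
\eta_0&=\frac12+p\bar a+\frac{q(p'-1)}2=c-q+\frac{q(p+p')}2.
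\end{align*}

\begin{prop}
\label{prop:Formula}
There is an isomorphism $H\cong H(K)$, under which the deck group permutes
the coordinates cyclically, such that for $0\leq\lambda\leq1$,
$$U_K(n)(2\lambda)=2D_n(\eta_0+\lambda P)-2D_0(\eta_0+\lambda P).$$
\end{prop}

For the proof we need some notation. Let $G$ be a negative-definite tree,
with plumbed four-manifold $X(G)$ and boundary $Y(G)$. For a vertex $w$, we
write $\ell_w$ for the coefficient of $w$ in $\ell\in H_2(X(G);\Z)$, and
$w^*\in H^2(X(G);\Z)$ for the class $\ell\mapsto\ell_w$. The canonical
characteristic vector $\kk_0$ is given by $\kk_0(w)=-2-w\cdot w$. Let
$$\chi(\ell)=-\tfrac12\big(\kk_0(\ell)+\ell\cdot\ell\big)
=\tfrac18\big(\kk_0^2-(\kk_0+2\PD[\ell])^2\big).$$

The input from Floer homology is the following statement. For graphs with
at most two bad vertices, it is due to Alfieri~\cite{Alfieri}.

\begin{theorem}
\label{thm:Lattice}
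Let $v$ be a vertex of a negative-definite tree $G$, and let $L\subset Y(G)$
be the boundary of a disk fiber over $v$. If $L$ is null-homologous, then
$$\Upsilon_{L,\spinc}(2\lambda)=\max_{\kk\in\Char_\spinc(G)}
\frac{(1-\lambda)\kk^2+\lambda(\kk+2v^*)^2+|G|}{4}.$$
\end{theorem}

\begin{proof}
Borodzik, Liu and Zemke~\cite{BLZ} prove that, for plumbed knots in rational
homology spheres, the knot Floer complex is equivalent, with its absolute
gradings, to the knot lattice complex of~\cite{OSSknots}. This is a weighted
cellular chain complex for a decomposition of $\R^{|G|}$ into cubes with vertex
set $\Char_\spinc(G)$. The two gradings of a vertex $\kk$ are
$(\kk^2+|G|)/4$ and $((\kk+2v^*)^2+|G|)/4$. Since $\R^{|G|}$ is contractible,
each vertex is a non-torsion cycle in the $t$-modified complex, and each
non-torsion cycle involves some vertex. The formula follows.
\end{proof}

(Other orientation conventions conjugate the $\SpinC$ structures. This
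replaces $n$ by $-n$, and does not affect Proposition~\ref{prop:Formula}.)

To evaluate the maximum, we use the following facts from~\cite[Sections 7, 9
and 11]{Nemethi}. Suppose that $G$ is rational, and let
$\tau(y)=\min\{\chi(\ell)\mid\ell_v=y\}$. For $y\geq0$, there is a
coefficientwise smallest class $x(y)$ with $x(y)_v=y$ and $x(y)\cdot w\leq0$
for all $w\neq v$, and
\begin{equation}
\label{eq:Laufer}
\tau(y+1)-\tau(y)=1-x(y)\cdot v.
\end{equation}
Let $B$ be a component of $G-v$, and call its vertex $b$ adjacent to $v$ the
\emph{root}. The coefficient $\xi_B(y)=x(y)_b$ depends only on $(B,b)$ and $y$.
It is the sum of a linear function and a function of period $\det B$, where
$\det B$ is the order of the discriminant group. If $B$ is a chain rooted at
one end, with continued fraction $\det B/\omega$, then
$\xi_B(y)=\lceil y\omega/\det B\rceil$.

Define a function of period $\det B$ by
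$$\delta_B(y)=\max\big\{\kk^2/8\ \big|\
\kk\in\kk_0+2yb^*+2\PD[H_2(X(B);\Z)]\big\}.$$
Apply Equation~\eqref{eq:Laufer} to the graph $B\cup v$. Its function $\tau$
is a quadratic polynomial minus $\delta_B$, so
\begin{equation}
\label{eq:Branch}
\delta_B(y+1)-\delta_B(y)-\xi_B(y)\quad\text{is an affine function of $y\geq0$.}
\end{equation}

Now let $f$ be a germ with link $K$, let $G_K$ be the graph of its minimal
embedded resolution, and let $v$ be the last exceptional curve. The graph
$G_K$ is rational and unimodular, and $G_K-v$ has two components
(see~\cite{EN}). One is a chain $C$, rooted at an end, with $\det C=p$. The
other, $B$, has $\det B=q$ and contains the first exceptional curve $o$. The
order of $f$ along $v$ is $pq$, and its order along each curve of $B$ is
divisible by $p$. The order of a generic linear function along $v$ is $pm$.
By unimodularity, $b^*$ generates the discriminant group of $B$.

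\begin{lemma}
\label{lemma:Branch}
For the graph $G_K$ and $y\geq0$, we have
\begin{equation}
\label{eq:Tau}
\tau(y+1)-\tau(y)=1+\max\{k\in\Z\mid y-kN(K)\text{ is in the semigroup of }K\}.
\end{equation}
Moreover, $\delta_B-\delta$ is constant.
\end{lemma}

\begin{proof}
By unimodularity, a class $\ell$ is determined by the integers
$k_w=-\ell\cdot w$, which are arbitrary, and
$\ell_v=\sum_wk_w\,\mathrm{ord}_w(f)$. The numbers $\mathrm{ord}_w(f)$ with
$w\neq v$ generate the semigroup of $K$. Among the classes with $\ell_v=y$ and
$k_w\geq0$ for $w\neq v$, the smallest one has the largest $k_v$. So
Equation~\eqref{eq:Tau} follows from Equation~\eqref{eq:Laufer}.

An integer $y$ lies in $pS+q\Z_{\geq0}$ if and only if $y\geq p\,a(y)$. Thus
the maximum in Equation~\eqref{eq:Tau} is $\lfloor(y-p\,a(y))/pq\rfloor$.
The fractional part of $(y-p\,a(y))/pq$ has period $p$. Since
$x(y)\cdot v=-y+\xi_B(y)+\xi_C(y)$, we see that $\xi_B(y)-a(y)/q$ is a linear
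function plus one of period $p$. It is also a linear function plus one of
period $q$, and so it is affine. By~\eqref{eq:Branch}, the periodic function
$\delta_B-\delta$ has affine increments, and hence is constant.
\end{proof}

\begin{lemma}
\label{lemma:Plumbing}
The manifold $\Sigma(K)$ is the boundary of a negative-definite tree $G$,
which consists of a vertex $v$ joined to the roots $b_1,\ldots,b_r$ of $r$
copies of $B$, and to an end of a chain $C'$ with $\det C'=p'$. The deck group
permutes the copies of $B$ cyclically, and $\widetilde K$ bounds a disk fiber
over $v$. There is a deck-invariant integral class $Z$ with $\PD[Z]=-v^*$ and
$Z_v=P$.
\end{lemma}

\begin{proof}
We resolve the singularity $z^r=f$, whose link is $\Sigma(K)$. In the
embedded resolution of $f$, contract $C$ to a cyclic quotient point
$\C^2/\mu_p$, and take the normalization of the cover $z^r=f$. The order of
$f$ along each remaining compact curve is divisible by $r$. So the cover is
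branched only along the strict transform of $\{f=0\}$ and at the quotient
point. A neighborhood of $B$ is simply connected, and lifts to $r$ copies.
The preimage of $v$ is a cyclic cover of a sphere with two branch points,
hence a sphere. Near the quotient point, $f$ is a unit times $u^{pq}$, where
the coordinate $u$ on $\C^2$ vanishes along $v$. There the cover is
$\C^2/\mu_{p'}$, which is resolved by a chain $C'$ (empty if $p'=1$).
Finally, $\widetilde K$ is the link of $\{z=0\}$, and we let $Z$ be the compact
part of the divisor of $z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Formula}]
Lift $n\in H$ to an integer vector with $\sum n_i=0$, and consider
$\sum n_ib_i^*$. This class vanishes on $Z$. So if it equals $\PD[\ell]$, then
$\ell_v=0$, and restriction to the copies of $B$ shows that $q$ divides each
$n_i$. Conversely, if $q$ divides each $n_i$, we can construct such an $\ell$
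on each copy of $B$, and $\ell\cdot v=0$ because $\sum n_i=0$. Restriction to the
boundary therefore gives an injection $H\to H(K)$, which is an isomorphism by
Lemma~\ref{lemma:Exponent}. The vector $\kk_0$ is deck-invariant, so it
restricts to $\spinc_0$.

The characteristic vectors which represent $\spinc_0+n$ are
$$\kk=\kk_0+2\sum n_ib_i^*+2\PD[\ell].$$
Let $y=\ell_v$ and $\eta_1=\kk_0(Z)/2$, so that $\kk(Z)=2(\eta_1-y)$. Over
$\Q$, the lattice of $G$ is the orthogonal sum of the lattices of the
components of $G-v$ and the span of $Z$, and $Z\cdot Z=-P$. For fixed $y$, we
can maximize over each component separately. Thus the largest value of
$(\kk+2\lambda v^*)^2/8$ with $\ell_v=y$ is
\begin{equation}
\label{eq:FixedY}
\sum_i\delta_B(y+n_i)+\delta_{C'}(y)-\frac{(y-\eta_1-\lambda P)^2}{2P}.
\end{equation}

By~\eqref{eq:Branch}, the increments of $\delta_{C'}$ are
$\{-y\omega/p'\}-\frac{p'-1}{2p'}$ for some $\omega$ prime to $p'$, where
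braces denote the fractional part. When $\lambda=0$, the
expression~\eqref{eq:FixedY} has integer increments, because $\chi$ takes
integer values. For $n=0$, this says that
$$\frac{r(a(y)-\bar a)}q+\Big\{\frac{-y\omega}{p'}\Big\}-\frac{p'-1}{2p'}
-\frac{y+\frac12-\eta_1}{P}\in\Z.$$
Taking $y=0$ gives $\eta_1\equiv\eta_0\pmod P$. For general $y$, we then get
$$\{-y\omega/p'\}\equiv(y-p\,a(y))/P\equiv b(y)/p'\pmod 1.$$
So $\delta_{C'}-\epsilon$ is constant, and the maximum of~\eqref{eq:FixedY}
over $y$ is $D_n(\eta_0+\lambda P)$, up to a constant. The difference between
$(\kk+2\lambda v^*)^2$ and $(1-\lambda)\kk^2+\lambda(\kk+2v^*)^2$ depends only
on $\lambda$. The proposition now follows from Theorem~\ref{thm:Lattice}.
\end{proof}

\subsection{An example}

Let $K$ be the $(2,13)$ cable of the trefoil $T_{2,3}$, and let $r=2$. Then
$\eta_0\equiv\frac32\pmod{13}$, and the values of $13\,\delta(y)$ for
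$y=0,\ldots,12$ are
$$0,\,-7,\,-7,\,0,\,1,\,-4,\,-2,\,-6,\,-3,\,-6,\,-2,\,-4,\,1.$$
We find $13D_0(\eta_0)=-\frac98$ and $13D_{(6,7)}(\eta_0)=-\frac{73}8$. So the
two correction terms differ by $\frac{16}{13}$. As a check, $\Sigma(K)$ is
$13$-surgery on $T_{2,3}\#T_{2,3}$, and the surgery formula of~\cite{NiWu}
gives the values $1$ and $-\frac3{13}$.

\subsection{Translation by $p$}

The function $\delta$ is irregular, but it is simple along each residue class
modulo $p$. Let $k(y)\in\{0,\ldots,p-1\}$ satisfy $y+qk(y)\equiv0\pmod p$. For
$-p<y<q$, the integer $(y+qk(y))/p$ lies in $[0,q)$. If $k(y)\geq1$, it exceeds
$N-1\geq 2g$, and so belongs to $S$. Therefore
\begin{equation}
\label{eq:Apery}
a(y)=\frac{y+qk(y)}p+q\,\big[y\in p(\Z\setminus S)\big]\qquad(-p<y<q).
\end{equation}
Here $[\,\cdot\,]$ is $1$ if the enclosed statement holds, and $0$ otherwise.
Let
$$\phi(y)=\delta(y)-\frac{(y-c)^2}{2pq},\qquad \psi(y)=\phi(y)-\phi(y+p),$$
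and let $I$ be the set of integers $y$ with $p(2g-1)<y\leq q$. The midpoint of
$I$ is $c$.

\begin{lemma}
\label{lemma:Steps}
We have $\psi(y+q)=\psi(y)+1$, and
\begin{equation}
\label{eq:Psi}
\psi(y)=-\big[\lceil y/p\rceil\notin S\big]\qquad
\text{for }\ p(2g-1)-q<y\leq q-p.
\end{equation}
In particular, $\psi(y)\leq-1$ for $y\leq-p$, and $\psi(y)\geq0$ for
$y>p(2g-1)$. On each residue class modulo $p$, the function $\phi$ attains its
maximum exactly at the points of $I$. If $y$ and $y+1$ lie in $I$, then
\begin{equation}
\label{eq:PhiStep}
\phi(y+1)-\phi(y)=\frac{k(y)}p-\frac{p-1}{2p}.
\end{equation}
\end{lemma}

\begin{proof}
The first statement holds because $\delta$ has period $q$. Since
$p\bar a+\frac12-c=q(p-1)/2$, Equations~\eqref{eq:Delta} and~\eqref{eq:Apery}
give
$$\phi(y+1)-\phi(y)=\frac{k(y)}p-\frac{p-1}{2p}+\big[y\in p(\Z\setminus S)\big]
\qquad(-p<y<q).$$
This contains Equation~\eqref{eq:PhiStep}. Summing it over $p$ consecutive
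integers gives Equation~\eqref{eq:Psi} for $-p<y\leq q-p$, which is a full
period. The remaining range and the two inequalities follow by translating by
$q$. Moreover, $\psi(y)\leq0$ for $y\leq p(2g-1)$, and $\psi$ is negative at
the last $p$ of these integers. It vanishes for $p(2g-1)<y\leq q-p$, it equals
$1$ at the next $p$ integers, and it is non-negative afterwards. This locates
the maxima of $\phi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Properties}}
\label{sec:Properties}

\subsection{Recovering the knot}

Let $\Max_n(\eta)$ be the set of integers at which $E_{n,\eta}$ is maximal,
and let $w_n(\eta)$ be its diameter. The one-sided derivatives of $D_n$ are
$(y-\eta)/P$, where $y$ is the least or the greatest element of $\Max_n(\eta)$.
Thus $D_n'$ jumps by $w_n(\eta)/P$ at $\eta$. Since
$\Max_n(\eta+P)=\Max_n(\eta)+P$, the sum of $w_n$ over a period is $P$.

For $0<\theta<1$, let $T(\theta)$ be the set of integers $s\in[0,2g]$ which
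maximize $\theta s-|S\cap[0,s)|$, and let $\mu(\theta)$ be its diameter. The
next lemma is a form of the known relation between the upsilon invariant of
$J$ and its multiplicities (compare~\cite{FK}, \cite{BN}).

\begin{lemma}
\label{lemma:Mu}
We have $\mu(\theta)=\sum_{\{i\mid\theta m_i\in\Z\}}m_i$. Consequently
$\mu(\theta)\leq N-2g-1$ and $\sum_\theta\mu(\theta)=2g$, and the function
$\mu$ determines $J$.
\end{lemma}

\begin{proof}
The formula is clear for the unknot. Otherwise, apply Equation~\eqref{eq:Tau}
to $J$. The increment $\tau(s+1)-\tau(s)$ is $[s\in S]$ for $0\leq s<2g$, and
it is at least $1$ for $s\geq2g$. In the basis given by the total transforms
of the exceptional curves,
$$\tau(s)=\min\Big\{\sum_i\frac{k_i(k_i+1)}2\ \Big|\ k_i\in\Z,\
\sum_ik_im_i=s\Big\}.$$
In particular $\tau\geq0=\tau(0)$. So $T(\theta)$ is the set of all integers
maximizing $\theta s-\tau(s)$. It consists of the sums $\sum k_im_i$ in which
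each $k_i$ maximizes $\theta m_ik-k(k+1)/2$. There are two consecutive
choices of $k_i$ if $\theta m_i\in\Z$, and one otherwise. This proves the
formula. The next two statements follow from Equation~\eqref{eq:Mult}.
Finally, the numbers $\mu(1/d)$ for $d\geq2$ determine, by descending
induction on $d$, how many of the $m_i$ equal $d$.
\end{proof}

Let $L=\lfloor q/p\rfloor-2g$. Since $q>pN$, we have $\mu(\theta)<L$ for all
$\theta$. Define
$$\Theta(\eta)=\max_{n\in H}\big(w_0(\eta)-w_n(\eta)\big).$$

\begin{lemma}
\label{lemma:Jumps}
Write $\eta=c+\kappa q$. If $\kappa$ is an integer, then
$$pL\leq\Theta(\eta)\leq w_0(\eta).$$
If $\kappa$ has fractional part $\theta\neq0$, then
$$p\mu(\theta)\leq\Theta(\eta)\leq w_0(\eta)<p\mu(\theta)+p\leq pL.$$
\end{lemma}

\begin{proof}
Directly from the definitions,
$$E_{0,\eta}(y+p)-E_{0,\eta}(y)=r(\kappa-\psi(y)).$$
If $\kappa=j\in\Z$, the right-hand side is $-r\psi(y-jq)$. By
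Lemma~\ref{lemma:Steps}, $\Max_0(\eta)$ contains all the points of $I+jq$ in
some residue class modulo $p$. Since $|I|=q-2pg+p$, two of these points differ
by $pL$.

If $\kappa=j-1+\theta$, write $y=jq+ps-u$ with $0\leq u<p$. By
Lemma~\ref{lemma:Steps}, the right-hand side is positive for $s<0$, it equals
$r(\theta-[s\in S])$ for $0\leq s<2g$, and it is negative for $s\geq2g$. Thus,
for each $u$, the maximum is attained exactly when $s\in T(\theta)$. So
$w_0(\eta)<p\mu(\theta)+p$, and two points of $\Max_0(\eta)$ differ by
$p\mu(\theta)$.

It remains to show that if two points of $\Max_0(\eta)$ differ by $ph$, where
$h\geq0$, then $\Theta(\eta)\geq ph$. Take
$n=(ph,0,\ldots,0)-p'h(1,\ldots,1)\in H$. Up to a term independent of $y$,
$$E_{n,\eta}(y+p'h)=\frac1r\,E_{0,\eta}(y+ph)+\frac{r-1}r\,E_{0,\eta}(y).$$
This is maximal exactly when $y$ and $y+ph$ both lie in $\Max_0(\eta)$. Hence
$w_n(\eta)\leq w_0(\eta)-ph$.
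\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Properties}(1)]
Lift the coordinates of $n$ to integers divisible by $p'$. Then
$E_{n,\eta}(y)=\frac1r\sum_iE_{0,\eta+n_i}(y+n_i)$, and so
$$D_n(\eta)\leq\frac1r\sum_iD_0(\eta+n_i).$$
Integrating over a period gives $\int D_n\leq\int D_0$. Suppose that the
integrals are equal. Then the displayed inequality is an equality for every
$\eta$, so each $y\in\Max_n(\eta)$ satisfies $y+n_i\in\Max_0(\eta+n_i)$ for all
$i$. For generic $\eta$, it follows that $D_0'(\eta+n_i)=(y-\eta)/P$ is
independent of $i$. Thus each $n_i-n_j$ is a period of $w_0$. By
Lemma~\ref{lemma:Jumps}, the set where $w_0\geq pL$ is exactly $c+q\Z$. So all
the $n_i$ agree modulo $q$. Their sum vanishes modulo $q$, and $r$ is prime to
$q$, so $n=0$. Now apply Proposition~\ref{prop:Formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Properties}(3)]
Regard $\Theta$ as a function of $\lambda\in\R/\Z$, where
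$\eta=\eta_0+\lambda P$. The derivative of $D_0-D_n$ with respect to $\lambda$
jumps by $w_0-w_n$. By Proposition~\ref{prop:Formula}, the knots $K$ and
$\widehat K$ therefore have the same function $\Theta$. We mark the other
quantities belonging to $\widehat K$ with hats.

The parameter $\kappa$ is $p'\lambda$ plus a constant. So the set
$\Omega\subset\R/\Z$ on which $\kappa$ is an integer is a coset of the subgroup
of order $p'$. By Lemma~\ref{lemma:Jumps}, both $\Omega$ and $\widehat\Omega$
are superlevel sets of $\Theta$. One of them therefore contains the other, and
by symmetry we may assume that $\Omega\subset\widehat\Omega$. Then $p'$ divides
$\hat p'$. On the other hand, Lemmas~\ref{lemma:Mu} and~\ref{lemma:Jumps} give
$$p'q=\sum_\lambda w_0\geq\sum_\lambda\Theta\geq
\hat p'\hat p\,(\hat L+2\hat g)=\hat p'\hat p\,\lfloor q/\hat p\rfloor
>\frac{\hat p'q}2.$$
Hence $\hat p=p$ and $\widehat\Omega=\Omega$, and $\kappa-\hat\kappa$ is a
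constant integer. Away from $\Omega$, Lemma~\ref{lemma:Jumps} gives
$\mu(\theta)=\lfloor\Theta/p\rfloor=\hat\mu(\theta)$. By Lemma~\ref{lemma:Mu},
the two companions agree, and so $\widehat K=K$.
\end{proof}

\subsection{Indecomposability of the correction terms}

Let $F(n)=D_n(\eta_0)$. By the proof of Proposition~\ref{prop:Formula}, $F(n)$
is, up to a constant, the maximum of $\kk^2/8$ over the characteristic vectors
representing $\spinc_0+n$. It is invariant under all permutations of the
coordinates. For $z\in H$, write $\partial_zF(x)=F(x+z)-F(x)$.

The function $E_{n,\eta_0}$ has integer increments, so modulo $1$ we have
$F(n)\equiv\sum\delta(n_i)$ up to a constant. It follows from
Equation~\eqref{eq:Delta} that
\begin{equation}
\label{eq:Form}
\partial_n\partial_{n'}F\equiv\Lambda(n,n')\pmod1,\qquad\text{where}\quad
\Lambda(n,n')=\frac{\bar p}{q}\sum_in_in_i'
\end{equation}
and $\bar p$ is an inverse of $p$ modulo $q$. The form $\Lambda$ is
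non-degenerate on $H$, since $r$ is prime to $q$.

We say that $F$ \emph{splits} over $H'\oplus H''$ if
$\partial_{x'}\partial_{x''}F=0$ for all $x'\in H'$ and $x''\in H''$. This is
equivalent to the hypothesis of Theorem~\ref{thm:Properties}(2). We first show that in such
a splitting one summand is small.

\begin{lemma}
\label{lemma:Small}
If $F$ splits over a decomposition $H=H'\oplus H''$ into deck-invariant
subgroups, then one of the two subgroups is annihilated by $m$.
\end{lemma}

\begin{proof}
Let $o_1,\ldots,o_r\in G$ be the copies of the first exceptional curve $o$, and
let $u_i\in H$ be the class of $o_i^*$. Pull back a generic linear function
from $\C^2$, and let $Z'$ be the compact part of its divisor. Then
$\PD[Z']=-\sum o_i^*$, and the coefficient of $o_1$ in $Z'$ is $1$. Thus
\begin{equation}
\label{eq:SumOne}
\sum_iu_i=0,\qquad\sum_io_1^*\cdot o_i^*=-1.
\end{equation}
Restricting the corresponding divisor on $G_K$ to $B$, we get $o^*=-pm\,b^*$ in
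the discriminant group of $B$. So $u_i-u_j$ is the class of
$-pm(b_i^*-b_j^*)$, and these differences generate $mH$.

We claim that
\begin{equation}
\label{eq:Super}
\partial_{u_1}\partial_{u_i}F\geq o_1^*\cdot o_i^*\qquad(1\leq i\leq r).
\end{equation}
For $h\in H^2(X(G);\Z)$, let $\Phi(h)=\max_\ell\,(h(\ell)-\chi(\ell))$. Up to a
constant, the value of $F$ on the class of $h$ is $(\kk_0+2h)^2/8+\Phi(h)$.
So we must show that
$$\Phi(h+o_1^*+o_i^*)+\Phi(h)\geq\Phi(h+o_1^*)+\Phi(h+o_i^*).$$
This is the usual argument for submodular functions (compare~\cite{Topkis}).
Let $\ell$ and $\ell'$ realize the two maxima on the right, and let
$\ell\vee\ell'$ and $\ell\wedge\ell'$ be their coefficientwise maximum and
minimum. Distinct vertices have non-negative intersection number, so
$\chi(\ell\vee\ell')+\chi(\ell\wedge\ell')\leq\chi(\ell)+\chi(\ell')$. Using
$\ell\vee\ell'$ and $\ell\wedge\ell'$ in the two maxima on the left proves the
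claim.

Let $F'$ be the restriction of $F$ to $H'$, let $u_i'$ be the component of
$u_i$ in $H'$, and let
$$\gamma_i'=-\min_{H'}\partial_{u_1'}\partial_{u_i'}F'.$$
Define $\gamma_i''$ in the same way. These numbers are non-negative, since a
difference of a function on a finite group has mean zero. As $F$ splits,
Inequality~\eqref{eq:Super} gives $\gamma_i'+\gamma_i''\leq-o_1^*\cdot o_i^*$.
By Equation~\eqref{eq:SumOne}, then,
$$\sum_i\gamma_i'+\sum_i\gamma_i''\leq1.$$
Both sums are integers: by Equations~\eqref{eq:Form} and~\eqref{eq:SumOne},
$\sum\gamma_i'\equiv-\Lambda(u_1',\sum u_i')=0\pmod 1$, and likewise for $H''$.
So one of them vanishes, say the first. Then $\partial_{u_1'}\partial_{u_1'}F'$
is non-negative with mean zero, so it is zero. Since $u_1'$ has finite order,
$\partial_{u_1'}F'=0$, and hence $\partial_{u_1'}F=0$. The non-degeneracy of
$\Lambda$ gives $u_1'=0$. By deck-invariance all the $u_i'$ vanish, and so
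$mH'=0$.
\end{proof}

When $J$ is the unknot we have $m=1$, and Theorem~\ref{thm:Properties}(2)
follows. We assume from now on that $J$ is non-trivial, with cabling
parameters $(p_1,q_1),\ldots,(p_h,q_h)$. Let $\beta_i=q_ip_{i+1}\cdots p_h$. Then
$$m=p_1\cdots p_h,\qquad\beta_1>m,\qquad\beta_{i+1}>p_i\beta_i,\qquad
N=p_h\beta_h.$$
Recall (see~\cite{Wall}) that the smallest elements of $S$ in the $m$ residue
classes modulo $m$ form the set
$$\mathcal A=\Big\{\sum_{i=1}^hc_i\beta_i\ \Big|\ 0\leq c_i<p_i\Big\}.$$
Its largest element is
\begin{equation}
\label{eq:Largest}
2g-1+m=\sum_i(p_i-1)\beta_i\leq N-\beta_1\leq N-3.
\end{equation}

To exclude a small summand, we bound $F$ from below by averaging over $y$, and
then find two points at which the bound is sharp. By Lemma~\ref{lemma:Steps},
$\phi$ has the same mean $\phi_0$ over any $p$ consecutive elements of $I$. Let
$F_0$ be the sum of $r\phi_0$ and the mean of $\epsilon$. Given integer lifts of
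the coordinates of $n\in H$, we call $t_i=\eta_0+n_i-c$ the \emph{offsets} of
$n$. With this notation,
\begin{equation}
\label{eq:Offsets}
E_{n,\eta_0}(y)=\sum_i\phi(y+n_i)+\epsilon(y)
+\frac{(y-\eta_0)\sum_it_i}{pq}+\sum_i\frac{t_i^2}{2pq}.
\end{equation}

\begin{lemma}
\label{lemma:Lower}
There is a $q$-periodic function $Q\colon\R\to[0,\infty)$, equal to
$t^2/2pq$ for $|t|\leq p$, such that $F(n)\geq F_0+\sum_iQ(t_i)$ for all
$n\in H$.
\end{lemma}

\begin{proof}
Let $\bar\phi$ be the piecewise linear function whose value at
$y+\frac{pm-1}2$ is the mean of $\phi(y),\ldots,\phi(y+pm-1)$. By
Inequality~\eqref{eq:Largest}, $I$ contains all the integers within $pm/2$ of $c$, so
$\bar\phi(c)=\phi_0$. Define
$$Q(t)=\frac{t^2}{2pq}+\bar\phi(c+t)-\phi_0.$$
This has period $q$, because $\delta$ does. Choose a convex combination of the
uniform measures on $\{y,\ldots,y+pm-1\}$ and $\{y+1,\ldots,y+pm\}$, for a
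suitable $y$, whose mean is $\eta_0$. Averaging Equation~\eqref{eq:Offsets}
against this measure gives $F(n)\geq F_0+\sum Q(t_i)$.

We now calculate $Q$. The slope of $\bar\phi$ between $y+\frac{pm-1}2$ and
$y+\frac{pm+1}2$ is $-\frac1{pm}\sum_{j=0}^{m-1}\psi(y+pj)$. Suppose that this
interval meets $(c-q,c)$. Since $q>p(2g-1+m)$, all the arguments lie in the
range of Equation~\eqref{eq:Psi}, and the slope is
$$\frac1{pm}\,\big|\{\alpha\in\mathcal A\mid\alpha\geq\lceil y/p\rceil+m\}\big|.$$
The condition on $\alpha$ says that the interval lies to the left of
$p\alpha-\frac{pm-1}2$. Let $\alpha$ be uniformly distributed on $\mathcal A$,
and let $X=\alpha-\frac12(2g-1+m)$, which has mean zero. Then
$p\alpha-\frac{pm-1}2=c-\frac q2+pX$, and $|pX|<\frac q2-p$ by
Inequality~\eqref{eq:Largest}. Integrating the slope gives
\begin{equation}
\label{eq:Q}
Q(-t)=\frac{t^2}{2pq}-\frac1p\,\Ex\,\max\Big(pX+t-\frac q2,\,0\Big)
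\qquad(0\leq t\leq q).
\end{equation}
The expectation is $0$ for $t\leq p$, and it is $t-\frac q2$ for $t\geq q-p$.
By periodicity, $Q(t)=t^2/2pq$ for $|t|\leq p$.

It remains to see that $Q\geq0$. For random variables $X'$ and $X''$, write
$X'\preceq X''$ if $\Ex\,\rho(X')\leq\Ex\,\rho(X'')$ for every convex function
$\rho$. This relation is preserved by adding an independent variable to both
sides. Let $V_l$ be uniform on $[-l/2,l/2]$, so that $V_l\preceq V_{l'}$ for
$0\leq l\leq l'$. We have $X=X_1+\cdots+X_h$, where the $X_i$ are independent,
and $X_i$ is uniform on $p_i$ points with spacing $\beta_i$, centered at zero.
The sum of $X_i$ and an independent copy of $V_{\beta_i}$ is distributed as
$V_{p_i\beta_i}$. Since $p_i\beta_i<\beta_{i+1}$, induction gives
$X_1+\cdots+X_i\preceq V_{p_i\beta_i}$. Thus $pX\preceq V_{pN}\preceq V_q$. So the
expectation in Equation~\eqref{eq:Q} is at most
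$\Ex\max(V_q+t-\frac q2,0)=t^2/2q$.
\end{proof}

\begin{lemma}
\label{lemma:Sharp}
Let $e=(p,0,\ldots,0,-p)\in H$. There is an element $x\in H$ such that
$$F(x+e)-F(x)=\frac{p'}q,$$
and such that for every multiple $z$ of $e$,
$$F(x+z)>F(x)-\frac pq,\qquad F(x+e+z)>F(x+e)-\frac pq.$$
\end{lemma}

\begin{proof}
Let $x$ have offsets $t_i=p'(i-\frac{r+1}2)$, that is, coordinates
$$x_i=q+p'\Big(i-\frac{(q+1)(r+1)}2\Big).$$
These are integers, since $q$ and $r$ are not both even. Their sum is
$rq-qp(r+1)/2$, which is divisible by $q$. So $x\in H$. The first and last offsets
of $x$ are $\mp\frac{p-p'}2$, and those of $x+e$ are $\pm\frac{p+p'}2$.

Let $n$ be either $x$ or $x+e$. We claim that
\begin{equation}
\label{eq:Sharp}
F(n)=F_0+\sum_i\frac{t_i^2}{2pq}.
\end{equation}
We have $\sum t_i=0$, so by Equation~\eqref{eq:Offsets} we must maximize
$\sum\phi(y+n_i)+\epsilon(y)$. Let $I'=\bigcap_i(I-n_i)$. The $n_i$ differ by
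at most $2p$, and $|I|=q-2pg+p>3p$ by Inequality~\eqref{eq:Largest}. So $I'$
contains $p$ consecutive integers. By Lemma~\ref{lemma:Steps}, the maximum is
attained on $I'$.

Modulo $p$, the $n_i$ run through the $r$ classes which are congruent to $q$
modulo $p'$. So the $k(y+n_i)$ run through the $r$ elements of
$\{0,\ldots,p-1\}$ which are congruent to $p'-1-b(y)$ modulo $p'$. If $y$ and
$y+1$ lie in $I'$, Equation~\eqref{eq:PhiStep} now gives
$$\sum_i\big(\phi(y+1+n_i)-\phi(y+n_i)\big)=\frac{p'-1}{2p'}-\frac{b(y)}{p'}
=\epsilon(y)-\epsilon(y+1).$$
Thus the function to be maximized is constant on $I'$. Averaging over $p$
consecutive integers shows that its value there is $F_0$. This proves
Equation~\eqref{eq:Sharp}, and with it the formula for $F(x+e)-F(x)$.

Adding $z$ to $n$ changes only the first and last offsets, and the others
satisfy $|t_i|\leq p$. Lemma~\ref{lemma:Lower} and Equation~\eqref{eq:Sharp}
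therefore give
\[F(n+z)\geq F(n)-\frac{t_1^2+t_r^2}{2pq}>F(n)-\frac pq.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Properties}(2)]
Suppose that both summands are non-zero. By Lemma~\ref{lemma:Small}, we may
assume that the exponent $d_1\geq2$ of $H'$ divides $m$. Since $H'$ is a direct
summand of $(\Z/q\Z)^{r-1}$, we have $q=d_1d_2$ with $d_1$ and $d_2$ coprime.
Write $H=H_1\oplus H_2$, where $H_j$ is the subgroup annihilated by $d_j$. Then
$H'\subset H_1$ and $H_2=d_1H\subset H''$.

We first check that $F$ splits over $H_1\oplus H_2$. The elements $z\in H_1$
with $\partial_z\partial_uF=0$ for all $u\in H_2$ form a subgroup, which is
invariant under all permutations of the coordinates. It contains $H'$, and so
contains an element $n$ of order $d_1$. Subtracting from $n$ its image under a
transposition, and then permuting coordinates, we see that the subgroup
contains every permutation of $(n_i-n_j)(1,-1,0,\ldots,0)$. Since
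$rn_i=\sum_j(n_i-n_j)$, the differences $n_i-n_j$ generate the subgroup of order
$d_1$ in $\Z/q\Z$. So these elements generate $H_1$, as required.

Let $x$ and $e$ be as in Lemma~\ref{lemma:Sharp}. Write $e=z_1+z_2$, where
$z_j\in H_j$ is a multiple of $e$, and let $\Delta_j=F(x+z_j)-F(x)$. Since $F$
splits,
$$\Delta_1+\Delta_2=\frac{p'}q,\qquad\Delta_1=F(x+e)-F(x+e-z_1).$$
The two inequalities of Lemma~\ref{lemma:Sharp} give
$$|\Delta_1|<\frac pq<\frac1N<\frac1m\leq\frac1{d_1}.$$
On the other hand, $d_jz_j=0$, so Equation~\eqref{eq:Form} gives
$$0=F(x+d_jz_j)-F(x)\equiv d_j\Delta_j+\binom{d_j}2\Lambda(z_j,z_j)\pmod1.$$
Here $z_j=(s,0,\ldots,0,-s)$ with $q\mid d_js$, and
$\Lambda(z_j,z_j)=2\bar ps^2/q$. So the last term is an integer, and hence
$d_j\Delta_j\in\Z$. It follows that $\Delta_1=0$, and then that
$d_2\Delta_2=p'/d_1$ is an integer. This is impossible, since $d_1\geq2$ divides
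$q$, which is prime to $p$.
\end{proof}

This completes the proof of Theorem~\ref{thm:Properties}, and hence of
Theorem~\ref{thm:Main}.

\subsection{Further speculation}

The argument of Section~\ref{sec:Proof} uses only
Lemma~\ref{lemma:Exponent} and the three properties in
Theorem~\ref{thm:Properties}. It is natural to ask which other tight fibered
knots have these properties, with a view towards Baker's conjecture~\cite{Baker}
that concordant tight fibered knots are equal. We also do not know whether
algebraic knots are independent in the topological concordance group. By
Theorem~\ref{thm:Main}, any relation there would give a topologically slice knot
of infinite order in the smooth concordance group.

\end{document}
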